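\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\NUE}{NUE}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\diag}{diag}

\title{Ergodic decompositions of directional flows\\ on almost every translation surface}
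\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that on almost every translation surface of genus $g\ge2$, in every connected component of every stratum, the directions that are ergodic but not uniquely ergodic have Hausdorff dimension $1/2$. This is a special case of a realization theorem. Let $2\le k\le g$, with $k=2$ in hyperelliptic components and $k\le g-1$ in the other even-spin components. On almost every surface, and simultaneously for all probability vectors $a$ of length $k$, zero entries included, the directions with exactly $k$ ergodic measures in which flat area has weights $a$ form a set of dimension $1/2$. We obtain these directions from Dehn twists on cyclic splittings, choosing the exchanged areas by feedback. A slicing lemma that is uniform in the weights carries the result to almost every surface.
\end{abstract}

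\section{Introduction}\label{sec:intro}
Let $(X,\omega)$ be a translation surface of genus $g\ge2$, that is, a compact Riemann surface with a holomorphic one-form that does not vanish identically. The surfaces whose zeros have orders $\kappa_1,\dots,\kappa_s$ form a stratum $\cH(\kappa_1,\dots,\kappa_s)$. We fix a connected component $\cC$ of its area-one locus and give it the Masur--Veech measure. Hyperellipticity and spin parity tell the components apart \cite{KZ}. Put
\begin{equation}\label{eq:kC}
k(\cC)=\begin{cases}
2,&\cC\text{ hyperelliptic},\\
g-1,&\cC\text{ nonhyperelliptic with even spin},\\
g,&\text{otherwise}.
\end{cases}
\end{equation}
In particular, $k(\cC)=g$ for the principal stratum.

In a direction $\theta\in\mathbb{RP}^1$ with no saddle connection, the straight-line flow is minimal and has at most $g$ ergodic invariant probability measures \cite{Katok}. The flat area $\mu_X$ is a convex combination of them. Let $\Sigma_k$ be the closed simplex of probability vectors $a=(a_0,\dots,a_{k-1})$. We denote by $E(X;a)$ the set of directions with no saddle connection in which there are exactly $k$ ergodic measures, and these can be numbered so that
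\[
\mu_X=a_0\mu_0+\dots+a_{k-1}\mu_{k-1}.
\]
A positive entry of $a$ is the area of an ergodic component. A zero entry stands for an ergodic measure that is singular to area. We prove the following.

\begin{theorem}\label{thm:main}
Let $\cC$ be any connected component of a stratum of genus $g\ge2$. Almost every $X\in\cC$ has the following property. For every $2\le k\le k(\cC)$, every $a\in\Sigma_k$ and every open arc $J$ of directions,
\begin{equation}\label{eq:main}
\dim_H\bigl(E(X;a)\cap J\bigr)=\frac12 .
\end{equation}
\end{theorem}

The set of full measure does not depend on $a$. Thus one typical surface in the principal stratum displays every ergodic decomposition that Katok's bound permits. Let $\NUE(X)$ be the set of directions that are not uniquely ergodic, and let $\NE(X)\subseteq\NUE(X)$ consist of those in which $\mu_X$ is not ergodic. The vertex $a=(1,0)$ shows that these two sets are far from equal.

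\begin{corollary}\label{cor:ergodic}
\begin{enumerate}
\item For almost every $X\in\cC$, we have $\dim_H(\NUE(X)\setminus\NE(X))=1/2$.
\item Let $\pi$ be an irreducible permutation of $m$ letters and of genus at least two. In the $(m-1)$-dimensional simplex of interval exchanges with permutation $\pi$, those that are minimal and ergodic for Lebesgue measure, but not uniquely ergodic, have Hausdorff dimension $m-3/2$.
\end{enumerate}
\end{corollary}

For every surface, $\NUE(X)$ has measure zero \cite{KMS} and dimension at most $1/2$ \cite{Masur1992}. The latter gives the upper bound in \eqref{eq:main}. Masur and Smillie \cite{MasurSmillie} proved that the dimension is a positive constant almost everywhere in each component. The value $1/2$ was obtained by Athreya and Chaika \cite{AthreyaChaika} in $\cH(2)$ and by Chaika and Masur \cite{ChaikaMasur} in the hyperelliptic components. Recently Wei obtained it for both $\NE$ and $\NUE$ in $\cH(1,1)$ \cite{WeiGenusTwo} and in one nonhyperelliptic component of each $\cH(g-1,g-1)$ \cite{Wei}. For individual surfaces, see Cheung \cite{Cheung}, Cheung--Hubert--Masur \cite{CHM} and Wei--Yang \cite{WeiYang}. Examples with $g$ ergodic measures go back to Sataev \cite{Sataev}, and they exist in every Rauzy class \cite{Fickenscher}. These works do not prescribe the ergodic decomposition on a typical surface. We know of no earlier proof that a typical surface has even one direction in $\NUE(X)\setminus\NE(X)$.

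A count of parameters suggests that it should have none. The minimal exchanges with two ergodic measures form a union of disjoint segments. Each segment is obtained by reweighting the two measures, and its endpoints are the exchanges that are ergodic for Lebesgue measure. The union has codimension at least $1/2$, so one expects the endpoints to have codimension at least $3/2$. The circle of directions of a typical surface would then miss them. Corollary~\ref{cor:ergodic} says that the endpoints have the same dimension as the whole union. Larman \cite{Larman} constructed families of disjoint segments with unexpectedly large sets of endpoints. Here such a family arises from the dynamics.

Our construction starts from the cyclic splittings of Eskin--Masur--Zorich \cite{EMZ}. As in \cite{Wei}, we repeatedly twist along a curve that passes through all the pieces, and we keep the exchanged areas summable. This scheme goes back to \cite{MasurSmillie,CheungMasur}. Our pieces have arbitrary genus, and between twists each follows its own Rauzy induction. The alternation of free and restricted induction is modeled on \cite{Keane,ChaikaMasur}. No effective equidistribution is needed.

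Three further steps give the theorem. First, the $n$th twist exchanges areas of order $n^{-2}$, and we can set these amounts to high polynomial accuracy at polynomial cost. The free induction before that twist offers exponentially many choices. We can therefore steer the areas to any limit without losing dimension (\S\ref{sec:tree} and \S\ref{sec:steering}). Second, the cones of the induction are long in some directions and thin in others. We bound the mass of a ball by comparing volumes in successive generations (\S\ref{sec:volume}). Third, the measures that we construct depend on $a$ and on the imaginary parts of the periods, so the usual slicing theorem does not apply. However, the first $n$ generations depend on these parameters only to polynomial accuracy. This allows us to slice all the measures at once (\S\ref{sec:directions}). That argument combines the energy method for slices \cite{Mattila} with a decomposition into frequencies as in \cite{PeresSchlag}. Chaining over a parameter is used in a similar way for random measures in \cite{ShmerkinSuomala}.

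The first two steps are summarized in the next statement. We write $d=2g+s-1$ for the complex dimension of the stratum. The letters $\lambda$ and $\tau$ denote the real and imaginary parts of the periods.

\begin{theorem}\label{thm:quantitative}
Fix $\cC$, an integer $2\le k\le k(\cC)$ and $a^*\in\Sigma_k$. There are bounded convex open sets $\cU,\cV\subset\R^d$, with $0\notin\overline\cV$, and period coordinates $(\lambda,\tau)\in\cU\times\cV\mapsto X(\lambda,\tau)$ in the cone over $\cC$. There are also a neighborhood $O$ of $a^*$ in $\Sigma_k$ and probability measures $\rho_{a,\tau}$, for $(a,\tau)\in O\times\cV$, supported in one compact subset of $\cU$. They have the following properties, uniformly as $r\to0$.
\begin{enumerate}
\item[(a)] If $\lambda\in\supp\rho_{a,\tau}$, the vertical direction belongs to $E(X(\lambda,\tau);a)$.
\item[(b)] Every ball of radius $r$ has $\rho_{a,\tau}$-mass at most $r^{d-1/2-o(1)}$.
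\item[(c)] There are Borel partitions of $O$ and of $\cV$ into $r^{-o(1)}$ cells, with $a^*$ interior to its cell, such that measures whose parameters lie in the same cells are at Wasserstein distance at most $r$.
\end{enumerate}
\end{theorem}

We make no claim about $k>k(\cC)$. We also leave open the question of \cite{ChaikaMasur} whether $\dim_H\NUE(X)$ can lie strictly between $0$ and $1/2$ for an individual surface. Theorem~\ref{thm:main} does not extend to all surfaces. For instance, on a branched double cover of a torus only $a=(1/2,1/2)$ can occur with $k\ge2$.

Throughout, $|\cdot|$ is the $\ell^1$ norm, balls are Euclidean, and $\sigma_1\ge\sigma_2\ge\cdots$ denote singular values. The positive constants $c,C$, and those in $O(\cdot)$ and $\asymp$, depend only on data fixed before the construction begins.

\section{Connected components and cyclic systems}\label{sec:cyclic}
We begin with the facts that we need about components and permutations. A permutation is written as two rows of letters. It is \emph{standard} if the first letter of each row is the last letter of the other.

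\begin{theorem}[Kontsevich--Zorich, {\cite[Theorems 1 and 2]{KZ}}]\label{thm:KZ}
Each of $\cH(2g-2)$ and $\cH(g-1,g-1)$ has one hyperelliptic component, and no other component consists entirely of hyperelliptic curves. In genus two there are no further components. In genus three every stratum has one nonhyperelliptic component. When the zeros have even orders it has odd spin, and the hyperelliptic component has even spin. For $g\ge4$, a stratum has two nonhyperelliptic components, one of each parity, if all zeros have even orders, and one otherwise.
\end{theorem}

The parity can be computed from smooth simple closed curves $\alpha_i,\beta_i$ that avoid the zeros and form a symplectic basis. If $\ind$ denotes the winding number of the tangent vector, it equals
\begin{equation}\label{eq:parity}
\sum_{i=1}^g(\ind\alpha_i+1)(\ind\beta_i+1)\pmod 2 ;
\end{equation}
see \cite[\S3.1]{KZ}. Every component of a stratum of genus at least one, with marked points allowed, is obtained by suspending a standard permutation \cite{Rauzy,Veech1982,Yoccoz}.

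\begin{definition}\label{def:system}
A \emph{cyclic system} is a cyclically ordered list of \emph{pieces}, each consisting of a top row and a bottom row. One letter $e$, the \emph{link}, occurs once in every row. Each other letter belongs to one piece and occurs once in each of its rows. There are $q\ge1$ \emph{cylinders} and $p\ge1$ \emph{main pieces}, of the respective forms
\[
\begin{pmatrix}w&e\\ e&w\end{pmatrix},
\qquad
\begin{pmatrix}f_v&\cdots&e&\cdots&u_v\\ u_v&\cdots&e&\cdots&f_v\end{pmatrix}
\quad(1\le v\le p).
\]
In a main piece the link may occupy any interior position of each row. Deleting it leaves a standard permutation $\pi_v$ on a set $\cA_v$ of at least two letters. The set of cylinder letters is $\cA_0$.
\end{definition}

Let $d=1+\sum_{v=0}^p\#\cA_v$ be the number of letters, and let $\lambda\in\R_{>0}^d$. Each piece gives an interval, divided according to its top row and according to its bottom row. The map $T_\lambda$ translates each top subinterval onto the bottom subinterval with the same letter. The image lies in the same piece, except that the link is sent to the next piece. Define an antisymmetric matrix $\Omega$ by
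\[
(\Omega\lambda)_\alpha=\sum_{\text{pieces containing }\alpha}
\Bigl(\sum_{\beta\text{ before }\alpha\text{ in the bottom row}}\lambda_\beta
-\sum_{\beta\text{ before }\alpha\text{ in the top row}}\lambda_\beta\Bigr).
\]

Fix $\tau^*\in\R^d$ whose sum along each row is zero, and whose proper initial sums are positive in top rows and negative in bottom rows. To obtain one, give a letter of $\pi_v$ its bottom position minus its top position. Then put $\tau^*_e=-\eta$ and $\tau^*_w=\eta$ for a small $\eta>0$, and add $\eta$ to each $\tau^*_{f_v}$.

With side vectors $\lambda_\alpha+i\tau^*_\alpha$, the two rows of a piece bound a polygon. Gluing sides by the rule used for $T_\lambda$ gives a translation surface $X(\lambda,\tau^*)$. When $\lambda$ stays in a compact set, the same construction defines $X(\lambda,\tau)$ for all $\tau$ near $\tau^*$. The sides generate the homology relative to the vertices, and the only relations identify the copies of $e$. Hence $(\lambda,\tau)$ are period coordinates.

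The vertical flow returns to the diagonals joining the two extreme vertices of the polygons by the map $T_\lambda$. The vector
\begin{equation}\label{eq:heights}
h(\tau)=-\Omega\tau
\end{equation}
is positive. Up to a coboundary, its entries are the return times, summed over the copies in the case of $e$. A $T_\lambda$-invariant measure gives equal mass to all copies of $e$, since as much mass enters each piece as leaves it. So it has a vector $z\in\R^d_{\ge0}$ of masses, and the corresponding flow-invariant measure has total mass $\langle h(\tau),z\rangle$.

\begin{proposition}\label{prop:component}
For every $\cC$ and every $2\le k\le k(\cC)$, there is a cyclic system with $p=k-1$ main pieces whose surfaces, rescaled to area one, belong to $\cC$.
\end{proposition}

\begin{proof}
Suppose first that $\cC$ is hyperelliptic, of dimension $d$. Take one cylinder and one main piece with $d-1$ letters, counting $e$, whose rows are reverses of each other. The half-turns of the two polygons define an involution. The quotient is a sphere, and all vertices have the same image in it. So the surfaces lie in a hyperelliptic component, and this component is determined by $d$.

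For the other components we describe a main piece geometrically. Let $Y$ be a suspension of $\pi_v$. The nonextreme top vertices of its polygon correspond bijectively to the downward vertical separatrices at its zeros and marked points. The bottom vertices correspond to the upward ones. Thus we may insert the link at any downward separatrix, at a point $x^+$, and at any upward one, at a point $x^-$. Let $m^\pm$ be the orders of these points.

If $x^+\ne x^-$, the piece has two boundary loops, with corner angles $2\pi(m^\pm+1)+\pi$. If $x^+=x^-$, its boundary is connected and has two corners of total angle $2\pi(m^++2)$. A cylinder has two boundary loops of angle $\pi$. Consider a maximal run, possibly empty, of consecutive pieces with connected boundary. Together with the two adjacent boundary loops it produces one zero. Each piece of the run contributes $m^++2$ to the order of this zero. An adjacent loop contributes $m^\pm+1$ if it belongs to a main piece, and $0$ otherwise.

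Put $g_1=g-p$ and $g_2=\dots=g_p=1$. Divide a row of $2g-2$ cells into consecutive \emph{groups} of sizes $\kappa_1,\dots,\kappa_s$. Divide it also into consecutive \emph{segments} of sizes $2g_1,\dots,2g_p$. If the $v$th segment lies in one group, choose $Y_v\in\cH(2g_v-2)$ and $x^+=x^-$. Otherwise the groups cut it into parts of sizes $n_0,\dots,n_j$ with $j\ge1$. In that case choose
\[
Y_v\in\cH(n_0-1,n_1,\dots,n_{j-1},n_j-1),
\]
with $x^-$ the first point and $x^+$ the last. Arrange the pieces in order. Insert a cylinder wherever a segment and a group end together, including at the end of the row. By the preceding count, the zeros have orders $\kappa_1,\dots,\kappa_s$.

Suppose all $\kappa_i$ are even, and make the link very short. In \eqref{eq:parity} use symplectic bases of the $Y_v$, the core $\alpha$ of a cylinder, and a curve $\beta$ that crosses each link side once and misses the bases of the $Y_v$. Here $\ind\alpha=0$. If $g_1\ge2$, the point $x^+$ of $Y_1$ has positive order. Moving the link to the next downward separatrix there changes $\ind\beta$ by one and leaves the other indices unchanged. So both parities occur. If $g_1=1$, no segment is cut and every $Y_v$ is a torus with $x^+=x^-$. Each torus contributes $1$ to \eqref{eq:parity}, and $\beta$ makes one full turn in each. The parity is then $(g-1)+g$, which is odd. This agrees with \eqref{eq:kC}.

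It remains to avoid the hyperelliptic component. In genus three the parity does this, so let $g\ge4$. Suppose our surfaces lie in the hyperelliptic component. Make the link much shorter than all other saddle connections, and give the pieces distinct areas. The involution permutes the link sides, so it preserves every piece. Having derivative $-1$, it exchanges the two link sides of every piece. This forces $p=q=1$. As the link shrinks to zero, we obtain an involution of $Y_1$ that acts by $-1$ on homology. But $Y_1$ lies in $\cH(2g-4)$ or $\cH(g-2,g-2)$, in genus at least three, and we may choose it on a nonhyperelliptic curve. With that choice we have a contradiction. Theorem~\ref{thm:KZ} now identifies the component.
\end{proof}

From now on we fix such a system, so $k=p+1$. We put $h^*=h(\tau^*)$.

\section{Induction and Dehn twists on a cyclic system}\label{sec:moves}
We use two kinds of moves. Each replaces $T_\lambda$ by its first return map to shorter intervals with the same left endpoints. After a sequence of moves, the initial lengths are $\lambda=P\lambda'$, where $\lambda'$ gives the current lengths and $P$ is a nonnegative matrix of determinant one. We write $P_\alpha$ for the columns of $P$, and call $P\R^d_{\ge0}$ the \emph{cone} of the sequence.

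The first move is a \emph{Rauzy move} in one piece. Let $\alpha\ne e$ and $\beta$ be the last letters of its two rows, and suppose $\lambda'_\alpha>\lambda'_\beta$. We say that $\alpha$ \emph{beats} $\beta$. The loser $\beta$ moves, within its row, to the place just after $\alpha$. The length $\lambda'_\alpha$ decreases by $\lambda'_\beta$, and $P_\alpha$ is added to $P_\beta$. The link may lose but never wins. The second move is the Dehn twist along a curve that runs once through all the pieces.

\begin{lemma}\label{lem:twist}
Suppose $e$ is last in every top row. Let $\mathcal B$ be the set of letters that follow $e$ in the bottom rows, and suppose $y:=\sum_{\beta\in\mathcal B}\lambda'_\beta<\lambda'_e$. Shorten every interval by $y$. The first return map has the same rows and lengths, except that $\lambda'_e$ becomes $\lambda'_e-y$. The column $P_e$ is added to $P_\beta$ for each $\beta\in\mathcal B$.
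\end{lemma}

\begin{proof}
Let $y_i$ be the contribution of the $i$th piece to $y$, and measure each interval from its right end. The link sends $r\in(0,\lambda'_e]$ in the $i$th interval to $r+y_{i+1}$ in the next. A point with a letter in $\mathcal B$ lands at some $r\le y_i$ in its own interval. It then follows the link once around the cycle. It stays within distance $y$ of the right ends until it comes back to its own interval, at $r+y$. All other points of the shortened intervals return in one step.
\end{proof}

\begin{lemma}\label{lem:inverse}
For any sequence of moves, $\|P^{-1}\|\le C\|P\|$. The coordinate $(P^{-1}\tau^*)_e$ is negative. It is unchanged by Rauzy moves, and a twist decreases it by $\langle h^*,P_e\rangle$.
\end{lemma}

\begin{proof}
Let $\Omega'$ be the matrix of the current rows. We claim that $\Omega'=P^T\Omega P$. For a Rauzy move this is the usual identity in the piece concerned; the terms from other pieces do not involve the winner. In Lemma~\ref{lem:twist} we have $y=-(\Omega'\lambda')_e$. So the twist is a transvection for $\Omega'$ and preserves it. Consequently
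\begin{equation}\label{eq:duality}
(\Omega'\lambda')_\alpha=\langle P_\alpha,\Omega\lambda\rangle .
\end{equation}
Taking $\lambda=\tau^*$ and $\alpha=e$ gives the assertions about $(P^{-1}\tau^*)_e$, since $\tau^*_e<0$.

Call the sum of the lengths preceding $\beta$ in a row a \emph{position} of $\beta$, and regard it as a linear function of the initial $\lambda$. A position of $\beta$ changes only when some column $P_\alpha$ is added to $P_\beta$, and then it changes by $\pm(\Omega'\lambda')_\alpha$. By \eqref{eq:duality} and induction, each position of $\beta$ has norm $O(|P_\beta|)$. No letter is ever last in both rows of a piece. Hence each $\lambda'_\alpha$ is a difference of two positions, which bounds $P^{-1}$.
\end{proof}

\begin{lemma}\label{lem:measures}
Suppose $\lambda$ admits an infinite sequence of moves, with matrices $P^{(n)}$ all of whose columns tend to infinity in norm. Then $X(\lambda,\tau)$ has no vertical saddle connection. The vector of masses identifies the cone of finite $T_\lambda$-invariant measures with $\bigcap_nP^{(n)}\R^d_{\ge0}$.
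\end{lemma}

\begin{proof}
This is the classical argument of Keane and Veech; see \cite{Yoccoz}. Each downward separatrix of a vertex contains one interior division point of a top row. A move leaves this point fixed or replaces it by a preimage on the same separatrix. The intervals shrink to their left endpoints, so the point takes infinitely many values. Hence the separatrix is infinite, and the flow is minimal.

The towers over the current subintervals give nested partitions into intervals whose lengths tend to zero. An invariant measure with vector $z$ gives mass $((P^{(n)})^{-1}z)_\alpha$ to every floor over $\alpha$. It is therefore determined by $z$, and $z$ lies in all the cones. Conversely, for $z$ in all the cones, these masses are nonnegative and consistent, and they tend to zero. They define a nonatomic invariant measure.
\end{proof}

We next lift the Rauzy induction of $\pi_v$ to the $v$th main piece. Suppose $e$ is not last in either row. Perform a move of $\pi_v$; if $e$ has become last, let the same winner beat $e$. Afterwards $e$ is again not last in either row. Thus every path lifts, and a loop at $\pi_v$ returns the piece to the form in Definition~\ref{def:system}, perhaps with $e$ in other positions. If a path $\gamma$ has matrix $B_\gamma$, its lift acts on the letters $\cA_v\cup\{e\}$ by
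\begin{equation}\label{eq:lift}
\begin{pmatrix}B_\gamma&b_\gamma\\0&1\end{pmatrix},
\qquad |b_\gamma|\le C\|B_\gamma\| .
\end{equation}
The bound holds because anything added to the link column is also added to a column of $B_\gamma$. Write $\Delta_\gamma$ for the projectivized cone of $B_\gamma$.

\begin{theorem}[Avila--Gou\"ezel--Yoccoz, {\cite[\S4 and Theorem 4.7]{AGY}}]\label{thm:AGY}
At every irreducible permutation there are a loop $\gamma_*$ with positive matrix and a countable set of loops $\gamma$, each beginning with $\gamma_*$, such that the sets $\Delta_{\gamma\gamma_*}$ partition $\Delta_{\gamma_*}$ up to a null set. The map equal to $B_\gamma^{-1}$ on $\Delta_{\gamma\gamma_*}$ preserves an ergodic probability measure with density bounded above and below. The function equal to $\log\|B_\gamma\|$ on $\Delta_{\gamma\gamma_*}$ is integrable.
\end{theorem}

\begin{lemma}\label{lem:loops}
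There is $\vartheta\in(0,1/2)$ with the following property. For each $v\ge1$ and all large $R$, there is a set $\mathcal G_v(R)$ of at least $R^{\#\cA_v-o(1)}$ loops at $\pi_v$, none an initial segment of another. For each of them, all entries of $B_\gamma$ are $\asymp R$. For every lift, $(B_\gamma\ \ b_\gamma)$ is within $O(R^{1-\vartheta})$ of a matrix of rank one.
\end{lemma}

\begin{proof}
Let $\gamma_1,\gamma_2,\dots$ be the successive return loops of a point of $\Delta_{\gamma_*}$. By the subadditive ergodic theorem, $N^{-1}\log\|B_{\gamma_1\cdots\gamma_N}\|$ converges almost everywhere to a constant $\chi\in(0,\infty)$. Fix a small $\epsilon>0$ and put $N=\lfloor(1-\epsilon)\chi^{-1}\log R\rfloor$. For large $R$, at least half of the points satisfy
\[
R^{1-2\epsilon}\le\|B_{\gamma_1\cdots\gamma_N}\|\le R,
\qquad \|B_{\gamma'}\|\le R^{1/2},\quad\text{where }\gamma'=\gamma_1\cdots\gamma_{\lfloor N/3\rfloor}.
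\]
The matrix of $\gamma_1\cdots\gamma_N\gamma_*$ has comparable columns. Its projectivized cone therefore has measure $O(R^{-(1-2\epsilon)\#\cA_v})$. So there are at least $cR^{(1-2\epsilon)\#\cA_v}$ such loops, and their cones are disjoint. Append copies of $\gamma_*$ to each until its norm is at least $R$. The resulting loop $\gamma$ begins and ends with $\gamma_*$, so all entries of $B_\gamma$ are $\asymp R$.

Each factor of $\gamma'$ contracts the Hilbert metric by a fixed factor. Hence $\Delta_{\gamma'}$ has diameter $O(R^{-\vartheta})$, with $\vartheta$ independent of $\epsilon$. Write $\gamma=\gamma'\gamma''$. The columns of $B_\gamma$ lie in the cone of $B_{\gamma'}$. So does $b_\gamma=B_{\gamma'}b_{\gamma''}+b_{\gamma'}$, up to the error $|b_{\gamma'}|=O(R^{1/2})$. This gives the approximation by rank one. Finally, let $\epsilon$ tend to zero slowly with $R$.
\end{proof}

We shall also use two explicit loops in a main piece. In a \emph{$u$-cycle}, $u_v$ beats every other letter once, including $e$. In an \emph{$f$-cycle}, $f_v$ does so, beginning with $u_v$. Each cycle restores the rows and adds the winner's column to all other columns of the piece. During an $f$-cycle there is a moment when $e$ is last in the top row. At that moment $f_v$ follows $e$ in the bottom row, and $u_v$ does not.

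\section{A tree with adjustable exchange of area}\label{sec:tree}
Fix a compact neighborhood $H$ of $h^*$ in $\R^d_{>0}$ and a large integer $n_0$. Put
\begin{equation}\label{eq:scales}
R_n=2^n,\qquad L_{n_0-1}=1,\qquad L_n=n^{40}R_nL_{n-1}\quad(n\ge n_0).
\end{equation}
Thus $\log L_n\asymp n^2$ as $n\to\infty$. In particular, both $R_{n+1}$ and $\exp(O(n\log n))$ are $L_n^{o(1)}$.

\begin{definition}\label{def:stage}
A \emph{control} for stage $n$ consists of $h\in H$ and $\varepsilon_1,\dots,\varepsilon_p\in[\frac12n^{-2},2n^{-2}]$. We put $\varepsilon_0=1-\sum_{v\ge1}\varepsilon_v$. The stage consists of the following steps, where $P_\alpha$ always denotes the current column.
\begin{enumerate}
\item In each main piece, follow the lift of a loop in $\mathcal G_v(R_n)$.
\item In each cylinder, let $w$ beat $e$ exactly $m_w=\lceil\varepsilon_0L_n/(q\langle h,P_w\rangle)\rceil+m_w'$ times, where $m'_w$ is an integer in $[0,R_n]$.
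\item In each main piece, perform $l_v=\lceil\varepsilon_vL_n/\langle h,P_{u_v}\rangle\rceil$ $u$-cycles.
\item In each main piece, begin an $f$-cycle and pause when $e$ is last in the top row. Apply the twist, and then complete the $f$-cycles.
\item In each main piece, perform $N_v=\lceil(n^2-1)/\varepsilon_v\rceil$ $u$-cycles.
\item In each main piece, perform $n^{10}$ $f$-cycles.
\end{enumerate}
The loops in step 1 and the integers $m'_w$ are the \emph{free choices}.
\end{definition}

Perform stage $n_0$ once, with fixed free choices, $h=h^*$ and $\varepsilon_v=n_0^{-2}$ for $v\ge1$. The result is the \emph{root}. A \emph{word of level $n$} is a sequence of moves consisting of the root and stages $n_0+1,\dots,n$. We identify it with its matrix $P$. The words form a tree in which every vertex has finitely many children. At the end of a stage, the rows again have the form in Definition~\ref{def:system}.

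For a word $P$, put $D_v=P_{f_v}$ for $v\ge1$, and $D_0=P_w$ for one fixed cylinder letter $w$. For a nonzero $z\ge0$ write $[z]=z/\langle h,z\rangle$. An estimate on $[z]-[z']$ is independent of $h\in H$, up to a constant factor.

\begin{lemma}\label{lem:stage}
If $n_0$ is large, every word of level $n$ satisfies
\begin{equation}\label{eq:columns}
n^{-1}L_n\le|P_\alpha|\le n^{13}L_n\quad\text{for all }\alpha,
\qquad [P_\alpha]=[D_v]+O(n^{-10})\quad\text{for }\alpha\in\cA_v .
\end{equation}
At the root, $[D_v]$ is within $O(n_0^{-2})$ of a vector supported on $\cA_v$. Suppose $P'$ is a child of $P$ at level $n$, obtained with the control $(h,\varepsilon)$. Then its columns $D'_v$ satisfy
\begin{equation}\label{eq:exchange}
[D_0']=\sum_{v=0}^p\varepsilon_v[D_v]+O(n^{-6}),\qquad
[D_v']=n^{-2}[D_0']+(1-n^{-2})[D_v]+O(n^{-6})\quad(v\ge1).
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction. Write $\approx$ for equality up to $O(n^{-27}L_n)$. After step 1, every column is $\approx0$, and the columns of the main letters have norm at least $cn^{-41}L_n$. Let
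\[
W_0=\sum_wm_wP_w,\qquad W_v=l_vP_{u_v}\quad(v\ge1)
\]
be the vectors added to the link column in steps 2 and 3. For $0\le v\le p$, we have $\langle h,W_v\rangle\approx\varepsilon_vL_n$, and $W_v$ is a nonnegative combination of the old columns with letters in $\cA_v$. At the twist, the link column is
\begin{equation}\label{eq:link}
Z\approx W_0+\dots+W_p .
\end{equation}
All cylinder columns end the stage $\approx Z$.

Consider the $v$th main piece. After step 3, $P_{f_v}\approx W_v$. In step 4 the letter $u_v$ loses before the twist, and the twist adds $Z$ to $P_{f_v}$ but not to $P_{u_v}$. So after step 4,
\[
P_{u_v}\approx W_v,\qquad P_{f_v}\approx W_v+Z,
\]
and all columns are $O(L_n)$. Since $N_v\asymp n^4$, step 5 gives
\[
P_{f_v}=Z+(N_v+1)W_v+O(n^{-23}L_n),\qquad
\langle h,P_{f_v}\rangle=(n^2+O(n^{-2}))L_n ,
\]
and all columns are then $O(n^2L_n)$. Step 6 leaves $P_{f_v}$ unchanged and adds $n^{10}P_{f_v}$ to the other columns of the piece. This proves \eqref{eq:columns}, and also the assertion about the root. For $n>n_0$, the inductive hypothesis gives $[W_v]=[D_v]+O(n^{-10})$, and \eqref{eq:exchange} follows.
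\end{proof}

\begin{lemma}\label{lem:matrix}
Let $M$ be the matrix of stage $n$, so that $P'=PM$.
\begin{enumerate}
\item[(a)] The entries in row $e$ of $M$ lie in $[1,n^C]$. All other entries lie in $[cR_n,n^CR_n]$.
\item[(b)] $\sigma_{k+1}(M)\le n^CR_n^{1-\vartheta}$.
\item[(c)] The cones of distinct children of $P$ have disjoint interiors.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=FG$, where $F$ comes from steps 1 and 2. By \eqref{eq:columns}, $l_v\le n^C$ and $R_n\le m_w\le n^CR_n$. Hence $\|G\|\le n^C$ and $\|F\|\le n^CR_n$, and row $e$ of $F$ is a unit vector. This gives the upper bounds in (a). Express all columns in terms of those of $P$. Every final column is then at least the vector $Z$ of \eqref{eq:link}, coefficient by coefficient. The coefficient of $P_e$ in $Z$ is $1$, and all the others are at least $cR_n$. This proves (a).

For $v\ge1$, the rows of $F$ indexed by $\cA_v$ are within $O(R_n^{1-\vartheta})$ of rank one, by Lemma~\ref{lem:loops}. The rows indexed by $\cA_0$ are within $O(1)$ of multiples of row $e$, which is itself $O(1)$. So $F$ is within $O(R_n^{1-\vartheta})$ of a matrix of rank at most $p+1=k$. This proves (b).

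For (c), we check that an interior point of the cone of a child determines that child. Two different loops in step 1 reach a common state at which they make opposite moves. In steps 3 and 5, the last $u$-cycle is followed in its piece by $f_v$ beating $u_v$, which determines $l_v$ and $N_v$. At the twist the link is longer than every cylinder letter. So $m_w$ is the integer part of the ratio of the lengths of $w$ and $e$ before step 2.
\end{proof}

Suppose $P$ has level $n$, and $\lambda$ lies in the cone of a child of $P$, with $|\lambda|\asymp1$. Lemma~\ref{lem:matrix}(a) and \eqref{eq:columns} give
\begin{equation}\label{eq:margins}
\frac{n^{-C}}{L_n}\le(P^{-1}\lambda)_\alpha\le\frac{n^{C}}{L_n}\quad(\alpha\ne e),
\qquad
\frac{n^{-C}}{R_{n+1}L_n}\le(P^{-1}\lambda)_e\le\frac{n^{C}}{R_{n+1}L_n}.
\end{equation}

Define $\Pi:\R^d\to\R^k$ by $(\Pi z)_v=\sum_{\alpha\in\cA_v}z_\alpha$ for $0\le v\le p$. Let $U(P,h)$ be the $k\times k$ matrix with columns $\Pi[D_0],\dots,\Pi[D_p]$. By \eqref{eq:exchange}, stage $n$ changes each $[D_v]$ by $O(n^{-2})$. Together with the estimate at the root, this shows that $U(P,h)$ is always within $O(1/n_0)$ of a diagonal matrix with entries $\asymp1$. We take $n_0$ so large that $U(P,h)^{-1}$ is uniformly bounded.

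\begin{lemma}\label{lem:thin}
Every word of level $n$ satisfies $\sigma_{k+1}(P)\le L_n^{1-\vartheta+o(1)}$. If $\lambda,\tilde\lambda$ are vectors of bounded norm in its cone and $\Pi\lambda=\Pi\tilde\lambda$, then $|\lambda-\tilde\lambda|\le L_n^{-\vartheta+o(1)}$.
\end{lemma}

\begin{proof}
Norms of exterior powers are submultiplicative. So Lemma~\ref{lem:matrix} gives
\[
\sigma_1(P)\cdots\sigma_{k+1}(P)\le L_n^{k+1-\vartheta+o(1)} .
\]
Since $U(P,h)^{-1}$ is bounded, $\sigma_1(P)\cdots\sigma_k(P)\ge c\,|D_0\wedge\dots\wedge D_p|\ge L_n^{k-o(1)}$. The first assertion follows.

Let $V$ be the span of the $k$ longest axes of the image under $P$ of the unit ball. A bounded vector of the cone has $P^{-1}$-image of norm at most $L_n^{-1+o(1)}$. It is therefore within $L_n^{-\vartheta+o(1)}$ of $V$. Applying this to the $[D_v]$ shows that $\Pi|_V$ has a bounded inverse for large $n$. Applying it to $\lambda$ and $\tilde\lambda$ finishes the proof.
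\end{proof}

\begin{lemma}\label{lem:limit}
Along an infinite path in the tree, the vectors $[D_v]$ converge to linearly independent vectors $z_0,\dots,z_p$. The intersection of the cones along the path is the cone that they span. If $\lambda=\sum_vt_vz_v$ is a nonzero vector of this cone, then $T_\lambda$ has exactly $k$ ergodic measures, with mass vectors proportional to $z_0,\dots,z_p$.
\end{lemma}

\begin{proof}
The increments $O(n^{-2})$ are summable, and the limit of $U(P,h)$ is invertible. This gives the $z_v$, and they lie in every cone of the path. Conversely, write a vector of the intersection in terms of the columns at level $n$. By \eqref{eq:margins} the link term tends to zero. By \eqref{eq:columns} the remaining terms are within $o(1)$ of the cone spanned by the $z_v$. For a nonzero $\lambda$ in the intersection, all lengths are positive at every level, by \eqref{eq:margins}. So Lemma~\ref{lem:measures} applies.
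\end{proof}

\section{Steering the areas}\label{sec:steering}
Suppose $h=h(\tau)$ in Lemma~\ref{lem:limit}. Then each $z_v$ corresponds to a probability measure for the vertical flow on $X(\lambda,\tau)$, and the weights of flat area are proportional to $(t_v)$. If $b=\Pi\lambda$, then $(t_v)=\lim U(P,h)^{-1}b$. We therefore define
\begin{equation}\label{eq:areas}
A(P,b,h)=\text{the multiple of }U(P,h)^{-1}b\text{ whose entries sum to }1 .
\end{equation}
We use this only for $b$ within $O(1/n_0)$ of a nonnegative vector of norm $\asymp1$. There $A$ is bounded, and uniformly Lipschitz in $(b,h)$. Our aim is to fix $b$ first and then choose the path so that $A$ tends to $a$.

Let $\mathbf e_0,\dots,\mathbf e_p$ be the standard basis of $\R^k$. For a control $\varepsilon=(\varepsilon_0,\dots,\varepsilon_p)$ at stage $n$, define the matrix $S_n(\varepsilon)$ by
\[
S_n(\varepsilon)\mathbf e_0=\varepsilon,\qquad
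S_n(\varepsilon)\mathbf e_v=n^{-2}\varepsilon+(1-n^{-2})\mathbf e_v\quad(v\ge1).
\]
It maps $\Sigma_k$ into itself and equals $I+O(n^{-2})$. By \eqref{eq:exchange},
\begin{equation}\label{eq:U}
U(P',h)=U(P,h)S_n(\varepsilon)+O(n^{-6}).
\end{equation}
Write $S_n$ for the matrix with $\varepsilon_1=\dots=\varepsilon_p=n^{-2}$, and put
\[
Q_n=\lim_{N\to\infty}S_{n+1}S_{n+2}\cdots S_N .
\]
Then $Q_{n-1}=S_nQ_n$ and $Q_n=I+O(1/n)$. The sequence $Q_na$ lies in $\Sigma_k$ and tends to $a$. The next lemma shows that the areas can follow it, even when $a$ lies on the boundary of $\Sigma_k$.

\begin{lemma}\label{lem:steering}
Let $P$ have level $n-1$, let $a\in\Sigma_k$ and $h\in H$, and suppose $|A(P,b,h)-Q_{n-1}a|\le3n^{-5}$. There is a control $(h,\varepsilon)$, depending in a Borel way on these data, such that for all free choices the child $P'$ satisfies
\[
A(P',b,h)=Q_na+O(n^{-6}).
\]
\end{lemma}

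\begin{proof}
Write $A=A(P,b,h)$ and $A'=Q_na$, and put
\[
\Phi=A'_0+n^{-2}\sum_{v\ge1}A'_v .
\]
Since $A'\in\Sigma_k$, we have $\Phi\ge n^{-2}$. The equation $S_n(\varepsilon)A'=A$ is equivalent to
\[
\varepsilon_v=\frac{A_v-(1-n^{-2})A'_v}{\Phi}\qquad(1\le v\le p),
\]
because both of its sides have sum one. If $A$ were equal to $Q_{n-1}a=S_nA'$, the solution would be $\varepsilon_v=n^{-2}$. So $|\varepsilon_v-n^{-2}|\le3n^{-3}$, and $\varepsilon$ is a control. Now apply \eqref{eq:U}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantitative}(a) and (c)]
Let $P^{\mathrm{root}}$ be the root. Let $\mathfrak B\subset\R^k$ be the closed ball of radius $n_0^{-6}$ about $U(P^{\mathrm{root}},h^*)Q_{n_0}a^*$. The root matrix is positive by Lemma~\ref{lem:matrix}(a). So the vectors $\lambda$ of its cone with $\Pi\lambda\in\mathfrak B$ form a compact convex subset of $\R^d_{>0}$, on which $|\lambda|\asymp1$. Let $\cU$ be a small convex neighborhood of this set. Choose $\cV$ and $O$ within distance $n_0^{-6}$ of $\tau^*$ and $a^*$, with $\cV$ so small that $X(\lambda,\tau)$ is defined on $\cU\times\cV$ and $h(\cV)\subset H$. For $n_0$ large, the inequality
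\begin{equation}\label{eq:tracking}
|A(P,b,h(\tau))-Q_na|\le n^{-5}
\end{equation}
holds at the root, for all $b\in\mathfrak B$ and $(a,\tau)\in O\times\cV$.

For each $n$ choose Borel maps $a\mapsto a^{(n)}$ on $O$ and $\tau\mapsto\tau^{(n)}$ on $\cV$. We require that they move points by at most $n^{-6}$, that they take at most $n^C$ values, and that $a^{(n)}=a^*$ near $a^*$.

Fix $(a,\tau)$ and draw $b$ uniformly from $\mathfrak B$. Construct a random path as follows. Suppose \eqref{eq:tracking} holds at level $n-1$. Then Lemma~\ref{lem:steering} applies with $a^{(n)}$ and $h(\tau^{(n)})$. Use the control that it provides, and make the free choices uniformly and independently. The child satisfies \eqref{eq:tracking} at level $n$, since the total error is $O(n^{-6})$.

By \eqref{eq:tracking}, the limit of $U(P,h(\tau))^{-1}b$ is a positive multiple of $a$. So Lemma~\ref{lem:limit} gives a unique $\lambda$ that lies in all the cones of the path and has $\Pi\lambda=b$. We define $\rho_{a,\tau}$ to be the law of $\lambda$.

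Consider all $\lambda$ with $\Pi\lambda\in\mathfrak B$ that lie in the cones of some infinite path satisfying \eqref{eq:tracking} with $b=\Pi\lambda$. This set is compact, because the tree is finitely branching and the conditions are closed. It therefore contains $\supp\rho_{a,\tau}$. Lemmas~\ref{lem:measures} and~\ref{lem:limit}, with the remark before \eqref{eq:areas}, now give (a).

For (c), let $n=n(r)$ be the least integer with
\begin{equation}\label{eq:nr}
L_n^{-\vartheta/2}\le r .
\end{equation}
Then $L_n=r^{-2/\vartheta-o(1)}$, so $L_n^{o(1)}=r^{-o(1)}$. Partition $O$ according to the values of $a^{(j)}$ for $n_0<j\le n$, and partition $\cV$ in the same way. There are $\exp(O(n\log n))=r^{-o(1)}$ cells, and $a^*$ is interior to its cell. For two parameters in the same cells, use the same $b$ and the same free choices. The two paths agree through level $n$. By Lemma~\ref{lem:thin}, the two resulting points are at distance at most $r$.
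\end{proof}

\section{Volume estimates and the mass of balls}\label{sec:volume}
Let $\Lambda_n$ be the union of the cones of all words of level $n$. Passing to the next level loses a factor of about $R_{n+1}$ in volume. The next lemma shows that this loss is already visible at the scale $L_n^{-2}$. It is the source of the exponent $1/2$.

\begin{lemma}\label{lem:volume}
For all large $n$, and every ball $B(x,r)$ on which $|\lambda|\asymp1$,
\[
\vol\bigl(\Lambda_{n+1}\cap B(x,r)\bigr)\le\frac{n^C}{R_{n+1}}\,
\vol\bigl(\Lambda_n\cap B(x,r+L_n^{-2})\bigr).
\]
\end{lemma}

\begin{proof}
Fix a word $P$ of level $n$. Let $Y$ be the part of $B(x,r)$ covered by the cones of its children. By Lemma~\ref{lem:inverse} and \eqref{eq:link}, $|(P^{-1}\tau^*)_e|\ge cL_n$. Put $\xi=\tau^*/(P^{-1}\tau^*)_e$. Take $C_1\ge14$ large enough to serve as the exponent in \eqref{eq:margins}. Lemma~\ref{lem:inverse} and \eqref{eq:columns} give
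\[
|\xi|\le C/L_n,\qquad (P^{-1}\xi)_e=1,\qquad |P^{-1}\xi|\le n^{C_1}.
\]
Put $\delta=n^{C_1}/(R_{n+1}L_n)$ and consider the translates
\[
Y+2i\delta\xi,\qquad i\in\mathbb Z,\quad 0\le i\le n^{-4C_1}R_{n+1}.
\]
In the coordinates $P^{-1}\lambda$, the link coordinate on $Y$ lies in $[0,\delta]$, so the translates are disjoint. The other coordinates change by at most $2n^{-2C_1}/L_n$. By \eqref{eq:margins} they remain positive, so the translates stay in the cone of $P$. Each point is moved by at most $L_n^{-2}$. Hence $\vol Y$ is at most $n^{4C_1}/R_{n+1}$ times the volume of the part of that cone in $B(x,r+L_n^{-2})$. Sum over $P$, using Lemma~\ref{lem:matrix}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quantitative}(b)]
Let $r$ be small and suppose $B(x,r)$ meets $\supp\rho_{a,\tau}$. Define $n$ by \eqref{eq:nr}, and let $j\le n$ be the least integer with $L_j^{-2}\le r$. Then $L_j=r^{-1/2-o(1)}$ and $\sum_{i\ge j}L_i^{-2}\le2r$. Apply Lemma~\ref{lem:volume} at the levels from $j$ to $n-1$. This gives
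\begin{equation}\label{eq:upper-volume}
\vol\bigl(\Lambda_n\cap B(x,2r)\bigr)\le L_n^{o(1)}\,\frac{L_j}{L_n}\,\vol B(x,4r)
\le L_n^{-1}r^{d-1/2-o(1)} .
\end{equation}

Let $\mathcal W$ be the set of words of level $n$ that have a child whose cone meets $B(x,r)$. For $P\in\mathcal W$, choose a point $\lambda$ of such an intersection. By \eqref{eq:margins} and \eqref{eq:columns}, there is a number $\delta=L_n^{-1-o(1)}$ such that $\delta\sigma_1(P)\le1$ and the ellipsoid $\lambda+\delta P(B(0,1))$ lies in the cone of $P$. Its semiaxes $\delta\sigma_i(P)$ have product $\delta^d$. By Lemma~\ref{lem:thin} and \eqref{eq:nr}, all but the first $k$ of them are at most $r$. So the ellipsoid meets $B(\lambda,r)$ in volume at least
\[
c\prod_{i=1}^d\min\{\delta\sigma_i(P),r\}\ge cr^k\delta^d .
\]
The cones of level $n$ have disjoint interiors. Comparison with \eqref{eq:upper-volume} yields
\begin{equation}\label{eq:count}
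\#\mathcal W\le L_n^{d-1}\,r^{d-k-1/2-o(1)} .
\end{equation}

Now condition on $b$. The controls are then determined by the past, so a word determines the free choices that led to it. Stage $i$ offers at least $R_i^{d-1-o(1)}$ free choices, by Lemma~\ref{lem:loops} and the equality $\sum_v\#\cA_v=d-1$. Thus each word of level $n$ has conditional probability at most $L_n^{-(d-1)+o(1)}$. If the random point lies in $B(x,r)$, its word belongs to $\mathcal W$, and $b$ is within $Cr$ of $\Pi x$. The last event has probability $O(r^k)$, with a constant depending on $n_0$. By \eqref{eq:count},
\[
\rho_{a,\tau}(B(x,r))\le O(r^k)\cdot\#\mathcal W\cdot L_n^{-(d-1)+o(1)}\le r^{d-1/2-o(1)} .\qedhere
\]
\end{proof}

\section{From the tree to almost every surface}\label{sec:directions}
The surface $X(\lambda+t\tau,\tau)$ is a horizontal shear of $X(\lambda,\tau)$. Its vertical direction corresponds to the direction $(-t,1)$ on $X(\lambda,\tau)$. We must therefore slice $\rho_{a,\tau}$ by lines parallel to $\tau$. Parametrize lines by $\ell=(\tau,y)$, with $\tau\in\cV$ and $y\in\tau^\perp$, and give them the measure $d\tau\,dy$.

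\begin{lemma}[Uniform slicing]\label{lem:slicing}
Fix $0<s<1/2$. There are a neighborhood $O'$ of $a^*$ in $\Sigma_k$ and a Borel set of lines $\ell=(\tau,y)$, of positive measure, on which
\[
\dim_H(\ell\cap\supp\rho_{a,\tau})\ge s\qquad\text{for every }a\in O'.
\]
\end{lemma}

\begin{proof}
Write $\zeta$ for an arbitrary parameter in $O\times\cV$. For now it is unrelated to the direction of the line. Let $\varphi$ be a smooth probability density with compact support, and put
\[
\varphi_i(x)=2^{di}\varphi(2^ix),\qquad
F_{\zeta,i}=\rho_\zeta*\varphi_i,\qquad
g_{\zeta,i}=F_{\zeta,i+1}-F_{\zeta,i}\qquad(i\ge0).
\]
These functions are supported in one fixed ball. Choose $\eta>0$ with $s+\eta<1/2$. For a function $g$, let $\|g\|_\ell$ be the norm of its restriction to $\ell$ in the Sobolev space $H^{(s-1)/2}(\ell)$.

Apply Plancherel's formula in $y$, and then average over $\tau$. Since $1-s<1$, we obtain
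\begin{align*}
\int\|g_{\zeta,i}\|_\ell^2\,d\ell
&\le C\int_{\R^d}|\widehat{g_{\zeta,i}}(\xi)|^2\int_{\cV}|\langle\xi,\tau\rangle|^{s-1}\,d\tau\,d\xi\\
&\le C\,2^{-i\eta}\int_{\R^d}|\widehat{\rho_\zeta}(\xi)|^2|\xi|^{s-1+\eta}\,d\xi .
\end{align*}
Here we used $|\widehat{\varphi_{i+1}}-\widehat{\varphi_i}|^2\le C(2^{-i}|\xi|)^\eta$. The last integral is comparable to the $(d-1+s+\eta)$-energy of $\rho_\zeta$ \cite[Chapter 12]{Mattila}. By Theorem~\ref{thm:quantitative}(b), it is bounded uniformly in $\zeta$.

Next apply Theorem~\ref{thm:quantitative}(c) with $r=2^{-(d+2)i}$, and choose one parameter from each product of cells. There are $2^{o(i)}$ of them. The function $\varphi_i$ has Lipschitz constant $O(2^{(d+1)i})$. So, within a product of cells, $g_{\zeta,i}$ varies by $O(2^{-i})$ in the supremum norm. Define
\[
G_i(\ell)=\Bigl(\sum_{\zeta\text{ chosen}}\|g_{\zeta,i}\|_\ell^2\Bigr)^{1/2}+C2^{-i}
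\]
on lines meeting the fixed ball, and $G_i=0$ on other lines. Then
\begin{equation}\label{eq:majorant}
\sup_\zeta\|g_{\zeta,i}\|_\ell\le G_i(\ell),\qquad \sum_i\|G_i\|_{L^2}<\infty .
\end{equation}

For almost every $\ell$, we have $\sum_iG_i(\ell)<\infty$. On such a line, for every $\zeta$, the restrictions of $F_{\zeta,i}$ converge in $H^{(s-1)/2}(\ell)$. The limit is a nonnegative measure $\nu_{\zeta,\ell}$ of finite $s$-energy, supported on $\ell\cap\supp\rho_\zeta$. If it is nonzero, its support has dimension at least $s$. Testing against a fixed cutoff function gives
\begin{equation}\label{eq:mass}
\Bigl|\nu_{\zeta,\ell}(\ell)-\int_\ell F_{\zeta,i}\Bigr|\le\Gamma_i(\ell):=C\sum_{j\ge i}G_j(\ell).
\end{equation}

We now match the parameter to the line. For $\ell=(\tau,y)$, put $f_i(\ell)=\int_\ell F_{(a^*,\tau),i}$. This is a Borel function of $\ell$, by Theorem~\ref{thm:quantitative}(c). For each $\tau$ we have $\int f_i\,dy=1$. On the other hand, $\int\Gamma_i\,d\ell\to0$ by \eqref{eq:majorant}. So there are $i$ and $\epsilon>0$ such that $f_i>\Gamma_i+\epsilon$ on a set of lines of positive measure.

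By Theorem~\ref{thm:quantitative}(c) again, there is a neighborhood $O'$ of $a^*$ such that $|\int_\ell F_{(a,\tau),i}-f_i(\ell)|\le\epsilon$ for all $a\in O'$ and all $\ell=(\tau,y)$. On our set of lines, \eqref{eq:mass} then shows that $\nu_{(a,\tau),\ell}\ne0$ for every $a\in O'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $k$, $a^*$ and $s<1/2$, and apply Theorem~\ref{thm:quantitative} and Lemma~\ref{lem:slicing}. The pairs $(\lambda,\tau)\in\cU\times\cV$ lying on the lines of that lemma have positive measure. After rescaling to area one, they give a set $\mathcal K\subset\cC$ of positive measure, which we may take compact. There is a constant $t_0$ with the following property. For every $X\in\mathcal K$ and every $a\in O'$, the directions $(-t,1)$ in $E(X;a)$ with $|t|\le t_0$ form a set of dimension at least $s$.

The Teichm\"uller flow $g_T=\diag(e^T,e^{-T})$ is ergodic on $\cC$ \cite{Masur1982,Veech1982}, and rotations preserve the measure. By Fubini's theorem, for almost every $X$ and almost every rotation $r_\theta$, we have $g_Tr_\theta X\in\mathcal K$ for arbitrarily large $T$. An affine map preserves ergodic decompositions and acts on directions by a diffeomorphism. The direction $(-t,1)$ on $g_Tr_\theta X$ corresponds to $(-te^{-2T},1)$ on $r_\theta X$. Hence, for almost every $X$,
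\[
\dim_H(E(X;a)\cap J)\ge s\qquad\text{for all }a\in O'\text{ and all open arcs }J .
\]
Finitely many such neighborhoods $O'$ cover $\Sigma_k$. Intersect the corresponding sets of full measure, over all $k\le k(\cC)$ and a sequence $s\uparrow1/2$. This gives the lower bound in \eqref{eq:main}. The upper bound is Masur's theorem \cite{Masur1992}, since $E(X;a)\subseteq\NUE(X)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
The first part follows from
\[
E(X;(1,0))\subseteq\NUE(X)\setminus\NE(X)\subseteq\NUE(X).
\]

For the second part, the suspensions $(\lambda,\tau)$ of $\pi$ are period coordinates on a stratum, possibly with marked points. Forgetting these points is a linear submersion to a stratum of the same genus. So Theorem~\ref{thm:main} applies to almost every suspension. Fix $\tau$ such that it applies for almost every $\lambda$. For small $t$, the exchange with lengths $\lambda+t\tau$ is a first return map of the flow in direction $(-t,1)$.

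Let $\mathcal E\subset\R^m_{>0}$ be the cone of length vectors described in the corollary. Almost every line parallel to $\tau$ that meets $\R^m_{>0}$ therefore meets $\mathcal E$ in dimension at least $1/2$. The slicing inequality \cite[Theorem 7.7]{Mattila} gives $\dim_H\mathcal E\ge m-1/2$. In the simplex this is $m-3/2$. The reverse inequality holds for the set of all exchanges that are not uniquely ergodic; see \cite{Masur1992}, \cite[\S6]{AthreyaChaika} and \cite{AAEKMU}.
\end{proof}

\end{document}
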